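# The Point Spectrum of Collapsing Nonlinear Schrödinger Waves in the Co-Exploding Frame: Stability in Every Dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Just above its critical exponent, the focusing nonlinear Schrödinger equation has a self-similar collapsing solution with a small blowup rate $G$. Chapman et al. described its linearization spectrum in one dimension by formal asymptotics and computation. Li has since proved its stability in dimensions $d\le10$, using a numerically verified coercivity property. We prove stability in every dimension, without numerical input. The key step shows that any oscillatory mode inherited from the soliton loses more by tunnelling than it gains from the rescaling. For $d\le10$ we also determine the entire finite-energy point spectrum, which consists of five real numbers. In every dimension the leftmost eigenvalue is exactly $-2G(1-s)$, where $s$ is the critical Sobolev index.

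## I. Introduction

The focusing nonlinear Schrödinger (NLS) equation models self-focusing in optics, plasmas and atomic condensates [2]. Beyond a critical exponent its solutions can collapse self-similarly. Such a solution is stationary in a frame that shrinks with it, so its stability becomes a spectral question.

Chapman, Kavousanakis, Charalampidis, Kevrekidis and Kevrekidis [1] studied this question for $d=1$ on a large interval. They found six eigenvalues, near $\pm2G$, near $\pm G$ and (twice) near $0$, together with a band near $\operatorname{Re}\lambda=-G$. The positive eigenvalues come from symmetries, so they concluded that the collapse is stable. They expected a similar picture in higher dimensions.

On the rigorous side, Merle, Raphaël and Szeftel [3] obtained a stable self-similar regime in low dimensions. Bahri, Martel and Raphaël [4] constructed the slightly supercritical profile for all $d$. Li reduced its nonlinear stability to a spectral statement [5] and determined the spectrum near the origin for all $d$ [6]. For $d\le10$ he then excluded eigenvalues away from the origin with $\operatorname{Re}\lambda>-G^{d+5}$ [7]. That step uses the Merle–Raphaël "spectral property", which has been checked with numerical help and, without radial symmetry, only for $d\le10$ [8]. Li also remarks that a substantially wider half-plane needs new ideas.

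The present work removes the restriction on the dimension. For $d\le10$ it replaces the half-plane by the whole complex plane.

Several ingredients have precedents. Perelman [9] compared a related operator with the soliton linearization for $d=1$, using Jost functions. The explicit free propagator is due to Carles [11] and is central to [5]. Expressing a decay rate as flux divided by mass is classical for shape resonances [12]. Lemma 3 is a variant of an argument of Kim [10].

Section II sets up the problem and Section III states the results. Section IV contains the proofs, and Section V lists what remains open. Two Appendices treat the edge of the soliton's continuous spectrum.

## II. Basic Mathematical Setup

We consider
$$i\psi_t+\Delta\psi+|\psi|^{2\sigma}\psi=0,\qquad x\in\mathbb R^d,\qquad 0<s:=\frac d2-\frac1\sigma\ll1. \tag{1}$$
Put $w=\sqrt{2G(t_*-t)}$, $\xi=x/w$, $r=|\xi|$ and $d\tau/dt=w^{-2}$. Then $\psi=w^{-1/\sigma}e^{i\tau}\Phi(\xi)$ solves Eq. (1) if
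$$\Delta\Phi-\Phi+iG(\Phi/\sigma+\xi\cdot\nabla\Phi)+|\Phi|^{2\sigma}\Phi=0.$$
Throughout, $(\Phi,G)$ is the radial solution of [4], for which $G\to0$ as $s\to0$.

Perturb $\Phi$ by $Xe^{\lambda\tau}+\bar Ye^{\bar\lambda\tau}$, and write
$$Z=(X,Y),\qquad \mu=\lambda-Gs,\qquad z=i\mu,\qquad \Lambda=\tfrac d2+\xi\cdot\nabla,\qquad D=i(\Delta-1)-G\Lambda .$$
The linearized problem is
$$(\mu-\mathcal D)Z=\mathcal VZ,\qquad \mathcal D=\begin{pmatrix}D&0\\0&\bar D\end{pmatrix},\qquad \mathcal V=i\begin{pmatrix}A&B\\-\bar B&-A\end{pmatrix}, \tag{2}$$
where $A=(\sigma+1)|\Phi|^{2\sigma}$ and $B=\sigma|\Phi|^{2\sigma-2}\Phi^2$. Its solutions are smooth by ellipticity.

We call $\lambda$ an *eigenvalue* if Eq. (2) has a nonzero solution in the finite-energy class
$$\mathcal E=\{Z:\ \nabla Z\in L^2,\ \langle r\rangle^{-1}Z\in L^2\},\qquad \langle r\rangle=(1+r^2)^{1/2}.$$
The map $(X,Y,\mu)\mapsto(\bar Y,\bar X,\bar\mu)$ preserves Eq. (2). We may therefore assume $\operatorname{Re}z\ge0$, and every formula for $X$ has a counterpart for $\bar Y$.

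For each degree $\ell$ fix a real normalized spherical harmonic $\Theta$. For $d=1$, the degrees $0$ and $1$ mean even and odd. Every eigenvalue has an eigenfunction of the form
$$X=r^{-\frac{d-1}2}e^{-iGr^2/4}f(r)\,\Theta,\qquad Y=r^{-\frac{d-1}2}e^{iGr^2/4}g(r)\,\Theta,$$
which we call a *mode*. Set $q=1-G^2r^2/4$, $B_1=e^{iGr^2/2}B$ and $c_\ell=(\ell+\frac{d-1}2)(\ell+\frac{d-3}2)$. Then
$$f''=(q-z+c_\ell r^{-2}-A)f-B_1g,\qquad g''=(q+z+c_\ell r^{-2}-A)g-\bar B_1f. \tag{3}$$
We write $y=(f,f',g,g')$. Regularity at the origin and Eq. (3) give the flux identity
$$J(r):=\operatorname{Im}(\bar ff'+\bar gg')=-\operatorname{Re}\mu\int_0^r(|f|^2-|g|^2). \tag{4}$$

Let $Q>0$ be the ground state of $\Delta Q-Q+Q^{1+4/d}=0$. At $G=0$, Eq. (2) becomes the soliton problem
$$(-\Delta+1-z)X=A_0X+B_0Y,\qquad(-\Delta+1+z)Y=A_0Y+B_0X, \tag{5}$$
with $A_0=(1+\frac2d)Q^{4/d}$ and $B_0=\frac2dQ^{4/d}$. In terms of $u=X+Y$, $v=Y-X$ and $L_\pm=-\Delta+1-(A_0\pm B_0)$, it reads
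$$L_+u=-zv,\qquad L_-v=-zu. \tag{6}$$

Let $\Omega_d$ be the set of $\omega\in(0,1]$ for which Eq. (5) with $z=\omega$ has a nonzero bounded solution, required to vanish at infinity if $d\ge3$. These are the frequencies of the soliton's internal and threshold modes.

We use the following known results. Here $\|\cdot\|$ is the $L^2$ norm, and $C,c>0$ denote constants independent of $G$.

**(K1) The profile** ([4]; [7], Proposition 2.3 and Corollary 2.4). One has $Gs\asymp e^{-\pi/G}$. The coefficients $A,B$ are smooth and converge to $A_0,B_0$ in $C^\infty_{\rm loc}$ as $G\to0$. Moreover,
$$|\nabla^kA|+|\nabla^kB|\le C_k\big(e^{-cr}+e^{-c/G}\langle r\rangle^{-2-k}\big).$$

**(K2) Low frequencies** ([6], Comment 2 after Theorem 1.1, proved there). There is $\delta>0$ such that the following holds for small $G$. Consider smooth nonzero solutions of Eq. (2) in $\dot H^{11}$ with $|\lambda|<\delta$ and $\operatorname{Re}\lambda>-10G$. In degree $1$ they occur only for $\lambda=\pm G$. In degree $0$ they occur only for $2G$, $0$, one value $-2G(1+o(1))$, and
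$$\lambda_*=-\frac{4\pi\kappa_Q^2+o(1)}{\int_0^\infty Q^2r^{d+1}dr}\,G^{-3}e^{-\pi/G},\qquad \kappa_Q=\lim_{r\to\infty}r^{\frac{d-1}2}e^rQ .$$
These values are real, and each radial profile is unique up to a factor. By the decay bounds given there, the solutions for $2G,G,0,\lambda_*$ lie in $\mathcal E$.

**(K3) The soliton** [13]. One has $L_-\ge0$ with kernel spanned by $Q$, and $L_+\ge0$ on $Q^\perp$. The kernel of $L_+$ is spanned by the $\partial_jQ$. Also $L_+\Lambda Q=-2Q$, and $Q'/Q\to-1$ at infinity.

**(K4) Asymptotic integration.**

- *Perron* [14]. Let $y\neq0$ solve $y'=(M+o(1))y$ with $M$ constant. Then $r^{-1}\log|y|$ tends to the real part of an eigenvalue of $M$, called the exponent of $y$. The direction $y/|y|$ approaches the sum of the generalized eigenspaces with that real part.
- *Levinson* [15]. Let $y'=(\operatorname{diag}(a_j(r))+M_1(r))y$, with $M_1$ integrable and no $\operatorname{Re}(a_j-a_k)$ changing sign. Then there is a basis of solutions $(e_j+o(1))\exp\int^r a_j$.

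## III. Principal Results

**Theorem 1.** *Let $d\ge1$. There is $c_0>0$ such that the following hold for all sufficiently small $s>0$.*

*(a) The eigenvalues with $\operatorname{Re}\lambda\ge-e^{-(\pi-c_0)/G}$ are exactly $2G$, $G$, $0$ and $\lambda_*$. Their eigenspaces have dimensions $1,d,1,1$.*

*(b) There is exactly one eigenvalue with $\operatorname{Re}\lambda\le-G(1-s)$. It equals $-2G(1-s)$, and its eigenspace has dimension $1$.*

*(c) If $\Omega_d$ is empty, as it is for $1\le d\le10$, the set of all eigenvalues is*
$$\{\,2G,\ G,\ 0,\ \lambda_*,\ -2G(1-s)\,\}.$$
*In any dimension, every sequence of further eigenvalues with $G\to0$ has a subsequence converging to $\pm i\omega$ for some $\omega\in\Omega_d$. Along it,*
$$\operatorname{Re}\lambda\le-\exp\Big(-\frac{\pi(1-\omega)+o(1)}G\Big). \tag{7}$$

The eigenvalues $2G$, $G$ and $0$ reflect changes of the blowup time, position and phase. Part (a) therefore gives spectral stability modulo symmetries, and identifies $\lambda_*$ as the least damped eigenvalue. Numerically assisted results enter only through the assertion that $\Omega_d$ is empty for $d\le10$.

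For $d=1$, part (b) says that $\lambda+2G=G(1-2/\sigma)$. The formal infinite-domain expansion in [1] has an additional factor $1+1/(72\pi^2)$, which should thus be $1$. The sixth mode of [1], at $\lambda=-G$, is $X=\Phi'+iG\xi\Phi$. It has infinite energy on the whole line.

**Corollary 1.** *Let $d\ge1$, let $s>0$ be small, and let $0<s'-s\ll1$. Every solution of Eq. (1) whose initial value differs from $\Phi$ by a sufficiently small element of $\dot H^{s'}$ blows up at a finite time $t_*$. After a fixed scaling, translation and phase shift, its difference from $\Phi$ in the co-exploding frame is $O((t_*-t)^{(s'-s)/2})$ in $\dot H^{s'}$. The same behavior occurs for a nonempty open set of data in $H^1$.*

*Proof.* Theorems 1.4 and 1.5 of [5] give these conclusions for all $d$ under one assumption. The discrete spectrum on $\dot H^{s'}$ in $\operatorname{Re}\lambda>-G(s'-s)$ must be $\{0,G,2G\}$, with algebraic multiplicities $1,d,1$.

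Theorem 1.1 of [6] proves this, for all $d$, within a fixed disc about the origin. By Lemma 2.5 of [7], also valid for all $d$, every $\dot H^{s'}$ eigenfunction for this half-plane has $\nabla Z\in L^2$. Hardy's inequality gives $r^{-s'}Z\in L^2$, so $Z\in\mathcal E$. Theorem 1(a) now excludes eigenvalues outside the disc. ∎

## IV. Theoretical Analysis Approach

Since $\lambda=\mu+Gs$, the rescaling adds a growth rate $Gs\asymp e^{-\pi/G}$ to every mode. We first show that modes converge to modes of the soliton as $G\to0$. We then show that a limit of frequency $\omega>0$ forces a loss by radiation at a rate of at least roughly $e^{-\pi(1-\omega)/G}$, which exceeds that growth. It is therefore unnecessary to know whether such soliton modes exist.

The operator $D$ is essentially skew-adjoint on $C_c^\infty$ and generates the unitary group [5, 11]
$$U(\tau)h(\xi)=e^{-i\tau-Gd\tau/2}\,(e^{iT\Delta}h)(e^{-G\tau}\xi),\qquad T=\frac{1-e^{-2G\tau}}{2G}. \tag{8}$$
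In particular, $\nabla U(\tau)=e^{-G\tau}U(\tau)\nabla$.

For an eigenfunction put $F=AX+BY\in H^1$. Differentiating Eq. (2) gives
$$(\mu+G-D)\nabla X=i\nabla F. \tag{9}$$
Hence, for $\operatorname{Re}\mu>-G$,
$$\nabla X=i\int_0^\infty e^{-(\mu+G)\tau}U(\tau)\nabla F\,d\tau. \tag{10}$$
The line $\operatorname{Re}\mu=-G$ is the line $\operatorname{Re}\lambda=-G(1-s)$ of Theorem 1.

**Lemma 1.** *Let $Z$ solve Eq. (2).*

*(i) If $\operatorname{Re}\mu>-G$ and $Z\in\mathcal E$, then $\nabla Z\in H^k$ for all $k$.*

*(ii) If $\operatorname{Re}\mu>0$ or $\operatorname{Re}\mu<-G$, then $Z\in\mathcal E$ if and only if $Z\in L^2$.*

*Proof.* Write $(\zeta-\mathcal D)^{-1}$ as a Laplace transform of the group, forward or backward in time. By Eq. (8) it is bounded on every $H^k$ if $\operatorname{Re}\zeta>0$, and on $L^2$ and $H^1$ if $\operatorname{Re}\zeta<-G$.

Split $\mathcal V=\mathcal V_1+\mathcal V_2$, with $\mathcal V_1\in C_c^\infty$ and $\mathcal V_2$ as small as we wish in $C^k$. Then
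$$(\mu+G-\mathcal D-\mathcal V_2)\partial_jZ=\mathcal V_1\partial_jZ+(\partial_j\mathcal V)Z .$$
If $\nabla Z\in H^{k-1}$, the right side is in $H^k$. The Neumann series for the inverse converges in both $L^2$ and $H^k$, so $\nabla Z\in H^k$. This proves (i).

In case (ii), the same argument applied to Eq. (2) shows that $Z\in L^2$ implies $Z\in H^1$. Conversely, let $Z\in\mathcal E$ and put $Z_1=(\mu-\mathcal D)^{-1}\mathcal VZ\in H^1$. The gradient of $Z-Z_1$ lies in the $L^2$ kernel of $\mu+G-\mathcal D$, so $Z-Z_1$ is constant. A nonzero constant lies in $\mathcal E$ only if $d=1$. It is then annihilated by $\mu-\mathcal D$ only if $\operatorname{Re}\mu=-G/2$. Thus $Z=Z_1$. ∎

### A. Passing to the soliton limit

For $\beta\in\{3/4,\,d+1\}$ define
$$N_\beta(Z)=\|\langle r\rangle^{-\beta}\nabla Z\|+\|Z\|_{L^2(r<1)}.$$
Integrate the divergence of $\xi r^{-2\beta-2}|Z|^2$ and use $d\ne2\beta+2$. For $Z\in\mathcal E$ and $R\ge1$ this gives
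$$\int_{r>R}r^{-2\beta-2}|Z|^2\le C\int_{r>R}r^{-2\beta}|\nabla Z|^2+C\int_{r=R}|Z|^2 . \tag{11}$$
In particular, $\|\langle r\rangle^{-\beta-1}Z\|\le CN_\beta(Z)$.

**Lemma 2.** *Take a sequence of modes with $G\to0$, $\operatorname{Re}\mu>-G$ and $N_{d+1}(Z)=1$. Along a subsequence, $\ell$ is constant, $z\to z_0\in\mathbb C$, and $Z\to Z_0\ne0$ in $N_{d+1}$ and in $C^\infty_{\rm loc}$. The limit solves Eq. (5). With $F_0=A_0X_0+B_0Y_0$, it satisfies*
$$\nabla X_0=\lim_{\epsilon\downarrow0}\,(-\Delta+1-z_0-i\epsilon)^{-1}\nabla F_0 \tag{12}$$
*and the corresponding formula for $\bar Y_0$.*

*Proof.* All constants in this proof are independent of $\mu$ and $\ell$.

*Removing the tail of the potential.* Let $\chi$ be a smooth radial cutoff, equal to $1$ for $r\le1$ and to $0$ for $r\ge2$. Put $F^{\rm in}=\chi(G\xi)F$ and $F^{\rm out}=F-F^{\rm in}$. Let $\mathcal X$ be the space with norm $\|\langle r\rangle^{d+1}(|h|+|\nabla h|)\|$. By (K1) and Eq. (11),
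$$\|F^{\rm in}\|_{\mathcal X}\le C,\qquad\|\langle r\rangle^{3/4}\nabla F^{\rm out}\|\le Ce^{-c/G}N_{3/4}(Z).$$

Equation (8) gives $\|U(\tau)\|_{L^1\to L^\infty}\le C(G/\sinh G\tau)^{d/2}$. Interpolate with unitarity and apply Hölder's inequality with $\langle r\rangle^{-3/4}\in L^{2d}$. This yields
$$\|\langle r\rangle^{-3/4}U(\tau)\langle r\rangle^{-3/4}\|_{L^2\to L^2}\le C(G/\sinh G\tau)^{1/2}.$$
The integral of the right side over $\tau>0$ is $CG^{-1/2}$. Equation (10) therefore gives
$$N_{3/4}(Z)\le CG^{-1/2}\big(1+e^{-c/G}N_{3/4}(Z)\big),$$
so $N_{3/4}(Z)\le CG^{-1/2}$. Consequently the contribution of $F^{\rm out}$ to $\langle r\rangle^{-3/4}\nabla X$ is $O(e^{-c/G})$ in $L^2$.

*Convergence of the remaining operator.* Define $K_G(\tau)=\langle r\rangle^{-d-1}U(\tau)\nabla$ as a map $\mathcal X\to L^2$. Its norm is at most $1$. Move the gradient onto the kernel in Eq. (8). The kernel of $U(\tau)\nabla$ at $(\xi,\xi')$ is then bounded by
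$$Ce^{-Gd\tau/2}\,T^{-d/2-1}(|\xi|+|\xi'|)\le C\tau^{-d/2-1}(|\xi|+|\xi'|),$$
where we used $\tau/T\le1+2G\tau$.

After multiplication by the two weights, this bound is square integrable in $(\xi,\xi')$. So $K_G(\tau)$ is compact, has norm at most $C\min(1,\tau^{-d/2-1})$, and converges in norm to $K_0(\tau)$ for each $\tau>0$. By dominated convergence, the Laplace transforms satisfy $\hat K_G(\zeta)\to\hat K_0(\zeta)$ in norm, uniformly for $\operatorname{Re}\zeta\ge0$. Thus
$$\langle r\rangle^{-d-1}\nabla X=i\hat K_0(\mu+G)F^{\rm in}+o(1)\quad\text{in }L^2. \tag{13}$$

*Compactness.* On the closed right half-plane, $\hat K_0$ is norm continuous and takes values in the compact operators. It vanishes at infinity by the Riemann–Lebesgue lemma. Hence the right side of Eq. (13) is precompact in $L^2$. Together with Rellich's theorem on the unit ball, this gives a subsequence converging in $N_{d+1}$ to some $Z_0$ of norm $1$.

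Different degrees are orthogonal, so $\ell$ is eventually constant. Pair Eq. (2) with a test function not orthogonal to $Z_0$. This shows that $\mu$ is bounded, and we may assume it converges. Interior elliptic estimates give convergence in $C^\infty_{\rm loc}$. Finally $F^{\rm in}\to F_0$ in $\mathcal X$, and Eq. (13) becomes Eq. (12). ∎

### B. The limiting problem

For $G=0$ and $z=\omega>0$, the limiting matrix of Eq. (3) has eigenvalues $\pm\sqrt{1-\omega}$, belonging to $f$, and $\pm\sqrt{1+\omega}$, belonging to $g$. We must rule out a solution with the fastest decay, because it might radiate too little.

For $\omega>1$, the next lemma is the critical case of Kim's theorem on embedded eigenvalues [10]. We also need $\omega\le1$. Like Kim's proof, ours uses the phase gradient $(v/Q)'$ and constrained positivity of $L_+$. The critical scaling makes it short.

**Lemma 3.** *Let $z=\omega>0$. No smooth solution of Eq. (5) in a single harmonic has exponent $-\sqrt{1+\omega}$.*

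*Proof.* Suppose one does. We may take it real, and we identify $u,v$ in Eq. (6) with their radial parts. By Perron's theorem, after a change of sign, both are positive for large $r$ and have logarithmic derivative tending to $-\sqrt{1+\omega}$.

Let $\ell\ge1$, and let $a\ge0$ be minimal with $u,v>0$ on $(a,\infty)$. If $a>0$, choose one of $u,v$ that vanishes at $a$. If $a=0$, choose either. Restrict it to $r>a$ and multiply by $\Theta$. This gives an $H^1$ function orthogonal to $Q$. The corresponding quadratic form, of $L_+$ or of $L_-$, equals $-\omega\int_a^\infty uv\,r^{d-1}dr<0$. This contradicts (K3).

Let $\ell=0$, and set $\eta=-(v/Q)'/(\omega r)$. This function is smooth on $[0,\infty)$. Since $\sqrt{1+\omega}>1$, it is positive for large $r$ and tends to zero. The equation $L_-v=-\omega u$ reads
$$r^{d-1}Qu=-(r^dQ^2\eta)'.$$
Let $(b,\infty)\subset(0,\infty)$ be the maximal half-line on which $\eta>0$, and let $a$ maximize $\eta$ on $[b,\infty)$. Then $a\eta'(a)=0$.

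Define $h=u+2\eta(a)\Lambda Q$ for $r>a$, and $h=0$ otherwise. Because $(r^dQ^2)'=2r^{d-1}Q\Lambda Q$, we have
$$r^{d-1}Qh=-\big(r^dQ^2(\eta-\eta(a))\big)'\qquad(r>a).$$
So $h(a)=0$, $h\in H^1$ and $h\perp Q$. For $r>a$ we also have $L_+h=-\omega v-4\eta(a)Q$. Integrating by parts,
$$\langle L_+h,h\rangle=-\omega\int_a^\infty hv\,r^{d-1}dr=\omega^2\int_a^\infty\eta\,(\eta-\eta(a))\,Q^2r^{d+1}dr<0 .$$
This again contradicts (K3). ∎

**Lemma 4.** *In Lemma 2, assume $\operatorname{Re}z\ge0$. Then either $z_0=0$ and $\ell\le1$, or $z_0=\omega\in\Omega_d$. In the second case*
$$\lim_{r\to\infty}\frac{|g_0|+|g_0'|}{|f_0|+|f_0'|}=0,\qquad \int_0^{r_0}(|f_0|^2-|g_0|^2)>0\quad\text{for all large }r_0. \tag{14}$$

*Proof.* The function $Z_0$ grows at most polynomially, so $F_0$ decays exponentially. If $z_0\ne1$, Eq. (12) determines $X_0$ up to a constant, and Eq. (5) forces that constant to vanish. Thus $X_0=(-\Delta+1-z_0-i0)^{-1}F_0$. The same reasoning shows that $Y_0$ always decays exponentially.

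Suppose $z_0\notin[1,\infty)$, so that $Z_0\in H^2$. If $z_0=0$, then (K3) gives $\ell\le1$. Otherwise Eq. (6) gives $u\perp Q$ and shows that $v$ is not a multiple of $Q$. Hence
$$-z_0\langle u,v\rangle=\langle L_-v,v\rangle>0,\qquad-z_0\overline{\langle u,v\rangle}=\langle L_+u,u\rangle\ge0. \tag{15}$$
Multiplying these gives $z_0^2\ge0$, so $z_0\in\Omega_d$.

Suppose $z_0>1$. Then $f_0$ is bounded and outgoing, meaning $f_0'-i\sqrt{z_0-1}\,f_0\to0$. Equation (4) gives $J\equiv0$, whence $f_0,f_0'\to0$. By Levinson's theorem, a solution tending to zero has exponent $-\sqrt{1+z_0}$. Lemma 3 excludes this.

If $z_0=1$, Appendix A shows that $1\in\Omega_d$. That fact is needed only for Theorem 1(c).

It remains to prove Eq. (14). Polynomial growth excludes the exponent $\sqrt{1+\omega}$, and Lemma 3 excludes $-\sqrt{1+\omega}$. Perron's theorem then gives the first assertion. The second is clear if $X_0\notin L^2$. If $X_0\in L^2$, then $Z_0\in H^2$, and Eq. (15) gives
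$$\omega(\|X_0\|^2-\|Y_0\|^2)=\langle L_-v,v\rangle>0.\qquad∎$$

### C. Boundary condition on a finite ball

Finite energy imposes an effective outgoing condition at the radius $R=2/G$. From here on, constants may depend on $\omega$ and $\ell$.

**Lemma 5.** *Take a sequence of modes of fixed degree with $G\to0$, $z\to\omega\in(0,1]$ and $\operatorname{Re}\mu\ge-G/2$. Then*
$$\int_R^{3/G}|y|^2dr\le CG^{-5}|y(R)|^2, \tag{16}$$
$$(1+\omega)\operatorname{Im}(\bar ff')\ge|f'|^2+\omega|f|^2-o(|y|^2)\quad\text{at }r=R. \tag{17}$$

*Proof.* For a smooth function $W$ one has
$$2\operatorname{Re}(\bar WDW)=-\nabla\cdot\big(2\operatorname{Im}(\bar W\nabla W)+G\xi|W|^2\big).$$
Take $W=\partial_jX$, which lies in $H^1$ by Lemma 1. The flux at infinity then vanishes along a sequence of radii. Since $GR=2$, Eq. (9) gives
$$2(\operatorname{Re}\mu+G)\int_{r>R}|\nabla X|^2=\mathcal J-2\operatorname{Im}\int_{r>R}\nabla\bar X\cdot\nabla F, \tag{18}$$
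where
$$\mathcal J=2\sum_j\int_{r=R}\operatorname{Im}\big(\overline{\partial_jX}\,(\partial_r+i)\partial_jX\big).$$

Angular derivatives and derivatives of $r^{-(d-1)/2}$ contribute $O(G)|y(R)|^2$ to $\mathcal J$. Also $q(R)=0$, so $f''(R)=-\omega f(R)+o(|y(R)|)$. Therefore, at $r=R$,
$$\tfrac12\mathcal J=\operatorname{Im}\big(\overline{(f'-if)}\,(f''-if')\big)+o(|y|^2)=(1+\omega)\operatorname{Im}(\bar ff')-|f'|^2-\omega|f|^2+o(|y|^2).$$

By (K1) and Eq. (11), the last integral in Eq. (18) is bounded by
$$Ce^{-c/G}\Big(\int_{r>R}|\nabla Z|^2+|y(R)|^2\Big).$$
Add the corresponding identity for $\bar Y$, whose boundary term is also $O(|y(R)|^2)$. This gives
$$\int_{r>R}|\nabla Z|^2\le CG^{-1}|y(R)|^2.$$
Equation (11) with $\beta=3/4$ now yields Eq. (16). Returning to Eq. (18), we find $\mathcal J\ge-o(|y(R)|^2)$, which is Eq. (17). ∎

### D. Eigenvalues

#### 1. The eigenvalues near $\lambda=0$

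Call a mode with $\operatorname{Re}\mu>-G$ *extra* if it is not one of the modes of (K2) for $2G,G,0,\lambda_*$. Take a sequence of extra modes with $G\to0$ and $\operatorname{Re}z\ge0$, and apply Lemmas 2 and 4.

If $z_0=0$, then $\ell\le1$ and eventually $|\lambda|<\delta$. By Lemma 1, the modes belong to the class described in (K2). The two remaining values listed there have $\operatorname{Re}\mu<-G$, so we have a contradiction. Hence $z_0=\omega\in\Omega_d$.

#### 2. The eigenvalues near $\lambda=\pm i\omega$

We prove Eq. (7) for this subsequence. The bound is immediate for terms with $\operatorname{Re}\mu<-G/2$, so we may assume that Lemma 5 applies.

*Differential inequalities.* Define $R'\in(R,3/G)$ by $q(R')=-\omega/2$, and fix a small $\epsilon\in(0,\omega/4)$. For $r\le R'$ put
$$\kappa=\sqrt{q+\omega},\qquad\alpha=\sqrt{(q-\omega)_+}+\epsilon,\qquad m=\sqrt{|q-\omega|+\epsilon^2},$$
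$$g_\pm=g'\pm\kappa g,\qquad p=\sqrt{|f'|^2+m^2|f|^2},\qquad M=p+|g_+|+|g_-| .$$
Then $\kappa\ge\omega/2$ and $\kappa-\alpha\ge\omega/4$. The quantity $M$ is comparable to $|y|$, with constants depending on $\epsilon$.

Set $\nu=\epsilon\omega/100$. Choose $r_0$ large, and then go far enough along the sequence. Almost everywhere on $[r_0,R']$ we have
$$|p'|\le\alpha p+\nu M,\qquad|g_-|'\le-\kappa|g_-|+\nu M,\qquad|g_+|'\ge\kappa|g_+|-\nu M. \tag{19}$$

To see this, note that Eq. (3) reads $f''=(q-\omega)f$ and $g''=\kappa^2g$, up to arbitrarily small multiples of $|y|$. The derivatives of $\kappa$ and $m^2$ are $O(G)$. So $g_\pm'=\pm\kappa g_\pm$ up to such errors. The main term of $(p^2)'$ is $2(q-\omega+m^2)\operatorname{Re}(\bar ff')$, whose modulus is at most
$$\frac{2(q-\omega)_++\epsilon^2}{m}\,p^2\le2\alpha p^2.$$

By Eq. (14) and local convergence, we can also arrange that
$$|g_\pm(r_0)|<\epsilon p(r_0),\qquad\int_0^{r_0}(|f|^2-|g|^2)>0, \tag{20}$$
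with $p(r_0)$ bounded away from zero along the sequence.

*The component $g$ stays small.* Let $P=p+|g_+|$. Where $|g_-|=\epsilon P$ we have $M\le2P$, and Eq. (19) gives
$$(|g_-|-\epsilon P)'\le(6\nu-\epsilon\omega/4)P<0 .$$
Hence $|g_-|\le\epsilon P$ throughout $[r_0,R']$. It follows that
$$M\le2P,\qquad P'\ge-(\alpha+\epsilon)P. \tag{21}$$

Where $|g_+|=\epsilon p$ we have $M\le4p$, and
$$(|g_+|-\epsilon p)'\ge(\epsilon\omega/4-8\nu)p>0 .$$
Thus, if $|g_+|\ge\epsilon p$ at some $r\le R$, this inequality persists up to $R'$. In that case $M\le4|g_+|/\epsilon$, and so $|g_+|'\ge\omega|g_+|/4$. This gives
$$|y(r)|\ge c_\epsilon e^{\omega(r-R)/4}|y(R)|\quad\text{on }[R,R'].$$
Since $R'-R\asymp1/G$, this contradicts Eq. (16).

We conclude that $|g_+|\le\epsilon p$ and $|g_-|\le2\epsilon p$ on $[r_0,R]$. Therefore
$$|g|+|g'|\le C\epsilon p\quad\text{on }[r_0,R], \tag{22}$$
with $C$ independent of $\epsilon$.

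*The outgoing flux.* We have $\int_0^R\sqrt{(q-\omega)_+}\,dr=\pi(1-\omega)/(2G)$. Integrating Eq. (21) and using $P\le 2p$ gives
$$p(R)^2\ge c_\epsilon\,e^{-(\pi(1-\omega)+8\epsilon)/G}.$$
At $r=R$ we have $p^2=|f'|^2+(\omega+\epsilon^2)|f|^2$. For small $\epsilon$, Eqs. (17) and (22) then imply $J(R)\ge p(R)^2/4$.

*The enclosed mass.* Let $I=\int_0^R(|f|^2-|g|^2)$. The normalization and Eq. (11) give $I\le CG^{-2d-4}$.

On $[r_0,R]$ we have $|f''|\le C(|f|+|g|)$. We also have the interpolation inequality $\int|f'|^2\le C\int(|f|^2+|f''|^2)$. With Eq. (22), these give
$$\int_{r_0}^R|g|^2\le C\epsilon^2\int_{r_0}^R(|f|^2+|g|^2).$$
For small $\epsilon$, the interval $[r_0,R]$ thus makes a nonnegative contribution to $I$. By Eq. (20), $I>0$.

*Conclusion.* Equation (4) and (K1) give, far enough along the sequence,
$$\operatorname{Re}\lambda=Gs-\frac{J(R)}I\le Ce^{-\pi/G}-e^{-(\pi(1-\omega)+9\epsilon)/G}.$$
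The negative term dominates because $9\epsilon<\pi\omega$. Since $\epsilon$ is arbitrarily small, Eq. (7) follows.

If Theorem 1(a) failed for every $c_0$, there would be a sequence of extra modes with $\operatorname{Re}\lambda\ge-e^{-(\pi-o(1))/G}$. This is incompatible with Eq. (7), since $\omega>0$. Part (a) is proved. We have also proved the assertions of (c) to the right of the line $\operatorname{Re}\mu=-G$, given that $\Omega_d$ is empty for $d\le10$ (Appendix B).

#### 3. The eigenvalue $\lambda=-2G(1-s)$

Consider $\mathcal M=\mathcal D+\mathcal V$ on $L^2$, and let $\Sigma=\operatorname{diag}(1,-1)$. From Eq. (2),
$$\mathcal M^*=-\Sigma\mathcal M\Sigma .$$
The usual Hamiltonian pairing therefore survives in $L^2$, centered at $\operatorname{Re}\lambda=Gs$.

The domain of $\mathcal D$ lies in $H^2_{\rm loc}$ and $\mathcal V$ vanishes at infinity, so $\mathcal V$ is relatively compact. Hence $\mu-\mathcal M$ is Fredholm of index zero for $\operatorname{Re}\mu\ne0$, and
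$$\dim\ker(\mu-\mathcal M)=\dim\ker(-\bar\mu-\mathcal M).$$

Let $\operatorname{Re}\mu<-G$. By Lemma 1(ii), both kernels coincide with the finite-energy eigenspaces. The reflected value $-\bar\mu+Gs$ has real part greater than $G$. By part (a), it is an eigenvalue exactly when it equals $2G$. This is equivalent to $\lambda=-2G+2Gs$, and the eigenspace is then one-dimensional.

### E. Continuous spectrum

It remains to exclude eigenvalues on the line $\operatorname{Re}\mu=-G$, near which [1] finds its continuous band. The functions
$$\phi_\pm=r^{-1/2\pm i(z-1)/G}e^{\pm iGr^2/4}$$
satisfy $\phi_\pm''=(q-z+O(r^{-2}))\phi_\pm$. Define amplitudes $b_\pm$ by
$$(f,f')=r^{-1/2}\sum_\pm b_\pm\,(1,\phi_\pm'/\phi_\pm),$$
and do the same for $g$, with $-z$ in place of $z$.

The four amplitudes solve a diagonal system with an $O(r^{-3})$ perturbation. On the line, the diagonal entries have real parts $\pm1/r$. The growing amplitudes are those of $e^{iGr^2/4}$ in $f$ and of $e^{-iGr^2/4}$ in $g$.

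Apply Levinson's theorem. A solution containing a growing basis element has $|f|+|g|\asymp r^{1/2}$. Any other nonzero solution has
$$|f'-\tfrac i2Grf|+|g'+\tfrac i2Grg|\asymp r^{-1/2}.$$
In the first case $\langle r\rangle^{-1}Z\notin L^2$, and in the second $\nabla Z\notin L^2$. This completes the proof of Theorem 1. ∎

## V. Conclusions & Future Challenges

Slightly supercritical self-similar collapse is spectrally stable modulo symmetries in every dimension. By the reduction in [5], it is also asymptotically stable. For $d\le10$, including the one-dimensional case of [1], the finite-energy point spectrum consists of exactly five real numbers.

Three questions remain open here. We have not decided whether $\Omega_d$ is empty for $d\ge11$, which would extend the five-eigenvalue list to all dimensions. We work on the whole space, so the finite-interval oscillations computed in [1] are not addressed. Finally, the argument needs small $G$, and does not reach cases such as the cubic equation in three dimensions.

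## Appendix A: Limits at the Band Edge

Let $z_0=1$ in Lemma 2. We show that $1\in\Omega_d$. By Eq. (12),
$$X_0=E*F_0+C_0,$$
where $E$ is the standard fundamental solution of $-\Delta$ and $C_0$ is a constant. Put $m_0=\int F_0$. It suffices to prove that $C_0=0$ if $d\ge3$, and that $m_0=0$ if $d\le2$.

Set
$$\theta=\frac{\mu+i+Gd/2}{2G},\qquad T_*=\frac1{2G},\qquad\varphi(T)=(e^{iT\Delta}F^{\rm in})(0).$$
Then $\operatorname{Re}\theta>(d-2)/4$ and $\rho:=G(1+|\theta|)\to0$.

At the origin, Eq. (2) reads $-2iG\theta X(0)=\Delta X(0)+F(0)$. We compute $\Delta X(0)$ by taking the divergence of Eq. (10). The part coming from $F^{\rm out}$ is exponentially small in $L^2(r<1)$ and solves a homogeneous elliptic equation there. Its divergence at the origin is therefore exponentially small too. Using Eq. (8) for the other part, we obtain
$$S[\varphi]:=\varphi(T_*)+\int_0^{T_*}\big[(1-T/T_*)^\theta-1\big]\varphi'(T)\,dT=-2iG\theta X(0)+O(e^{-c/G}). \tag{A1}$$

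The coefficients of Eq. (2) are uniformly bounded, with their derivatives, for $r\le3/G$. Interior estimates thus give $|\nabla^kF^{\rm in}|\le C_ke^{-cr}$. Consequently $\varphi$ and $\varphi'$ are uniformly bounded, and for $T\ge1$
$$\varphi(T)=m_G(4\pi iT)^{-d/2}+O(T^{-d/2-1}),\qquad m_G=\int F^{\rm in}\to m_0 .$$
This expansion may be differentiated in $T$.

**The case $d\ge3$.** Here $\operatorname{Re}\theta>1/4$. Integration by parts gives
$$S[\varphi]=2G\theta\int_0^\infty e^{-2G\theta\tau}\varphi(T(\tau))\,d\tau.$$
The integrand is bounded by $Ce^{-G\tau/2}(1+T)^{-d/2}\le C(1+\tau)^{-d/2}$. Divide Eq. (A1) by $2G\theta$ and pass to the limit:
$$X_0(0)=i\int_0^\infty(e^{i\tau\Delta}F_0)(0)\,d\tau=(E*F_0)(0).$$
Hence $C_0=0$.

**The cases $d=1,2$.** Put $\varphi_1=T^{-1/2}$ and $\varphi_2=(1+T)^{-1}$, and write $\varphi=m_G(4\pi i)^{-d/2}\varphi_d+\tilde\varphi$. Then $\int_0^\infty T|\tilde\varphi'|\,dT\le C$, and $|\tilde\varphi|+T|\tilde\varphi'|\le CT^{-3/2}$ for $T\ge1$.

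The bracket in Eq. (A1) is $O(G|\theta|T)$ for $T\le T_*/2$. Its modulus is at most $1+(1-T/T_*)^{-1/4}$ everywhere. It follows that $S[\tilde\varphi]=O(G|\theta|+G^{3/2})$, and hence
$$|m_G|\,|S[\varphi_d]|\le C(G|\theta|+G^{3/2}). \tag{A2}$$

For $d=1$, the Beta integral gives
$$S[\varphi_1]=\sqrt{2\pi G}\;\frac{\Gamma(\theta+1)}{\Gamma(\theta+1/2)} .$$
On $\operatorname{Re}\theta\ge-1/4$ this has no zeros, and by Stirling's formula its modulus is at least $c\rho^{1/2}$. Thus $m_G=O(\rho^{1/2})\to0$.

For $d=2$ we have $\operatorname{Re}\theta>0$, and
$$\frac{S[\varphi_2]}{2G}=\frac1{1+2G}+\int_0^1\frac{1-(1-x)^\theta}{(2G+x)^2}\,dx=1+\theta\log\frac1\rho+O(|\theta|+G).$$
To obtain the last equality, split the integral at $x=1/(2+2|\theta|)$. Below this point the numerator is $\theta x+O(|\theta|(1+|\theta|)x^2)$. Above it, the numerator has modulus at most $\min(2,|\theta\log(1-x)|)$.

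Since $\operatorname{Re}\theta>0$, the two main terms cannot cancel. Equation (A2) gives
$$|m_G|\le C\,\frac{|\theta|+G^{1/2}}{1+|\theta|\log(1/\rho)}\to0 .$$

## Appendix B: The Set $\Omega_d$ for $d\le10$

Theorem 1.1 of [7] states that, for $d\le10$, Eq. (5) has no nonzero $L^2$ solution with $z\ne0$. At $z=1$ it also excludes bounded solutions when $d=1$. When $d\ge2$, it excludes solutions with $\langle r\rangle^{-1/2-\epsilon}Z\in L^2$ for all $\epsilon>0$.

A solution as in the definition of $\Omega_d$ decays exponentially if $\omega<1$. If $\omega=1$, it is $O(r^{2-d})$ for $d\ge3$, and its nonradial harmonics are $O(r^{-1})$ for $d=2$. The only case not covered is a bounded radial solution with $d=2$ and $\omega=1$. We check that the virial argument of [7] excludes it too.

Take such a solution to be real. Then $Y$ and $\nabla X$ decay exponentially. Define
$$Q_1=\Lambda Q,\qquad Q_2=\Lambda Q_1,\qquad L_1=\tfrac12[L_+,\Lambda],\qquad L_2=\tfrac12[L_-,\Lambda].$$
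Each of $L_1,L_2$ is $-\Delta$ plus an exponentially decaying potential. Put $H(u,v)=\langle L_1u,u\rangle+\langle L_2v,v\rangle$.

For radial $H^1$ functions with $u\perp Q,Q_1$ and $v\perp Q_1,Q_2$, the spectral property ([8]; [7], Proposition 2.1) gives
$$H(u,v)\ge c\int\langle r\rangle^{-11/5}(u^2+v^2).$$
In two dimensions, logarithmic cutoffs extend this inequality to bounded functions with gradient in $L^2$.

Multiply the two equations (5) by $\Lambda X$ and $\Lambda Y$, integrate and add. The result is $H(u,v)=0$. Equation (6) also gives $u\perp Q$ and $v\perp Q_1$.

Let $n=\|Q_1\|^2=-\langle Q,Q_2\rangle$, $\gamma_1=-\langle u,Q_1\rangle/n$ and $\gamma_2=\langle v,Q_2\rangle/n$. Then $\tilde u=u+\gamma_1Q_1$ and $\tilde v=v+\gamma_2Q$ satisfy all four orthogonality conditions. Using $2L_1Q_1=L_+Q_2+2Q_1$ and $2L_2Q=L_-Q_1$, we find
$$H(\tilde u,\tilde v)=-\gamma_1(\gamma_2+2\gamma_1)n+2\gamma_1^2n+\gamma_1\gamma_2n=0 .$$
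Hence $\tilde v=0$, so $v$ is a multiple of $Q$. Equation (6) then gives $u=0$ and $v=0$.
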